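\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\dlog}{\operatorname{dlog}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
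\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Vojta's conjecture and Diophantine approximation on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that, over $\bQ$, Vojta's conjecture on rational points is equivalent to its most classical special case: the conjectural extension of the theorems of Roth and Schmidt to normal crossings hypersurfaces in projective space, at the real place only. We first prove that this special case implies a volume inequality for integer points of affine space, which amounts to an elementary inequality between $n$ polynomials and their Jacobian determinant. Next we transfer the volume inequality to smooth affine varieties with stably trivial cotangent bundle. Finally, we deduce Vojta's inequality, with truncated counting function, for every smooth projective variety. In particular, the case of projective space already implies the $abc$-conjecture and the Bombieri--Lang conjecture over $\bQ$.
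\end{abstract}

\maketitle

\section{Introduction}

Diophantine approximation has two long-standing conjectures which appear to be about different things. One would extend the theorems of Roth \cite{Roth} and Schmidt \cite{Sch} to forms of arbitrary degree, and concerns only the \emph{size} of the values of a polynomial. The other is the $abc$-conjecture of Masser and Oesterl\'e, which concerns \emph{repeated prime factors}: it predicts that
\[\max\{|a|,|b|,|c|\}\ll_\ep \rad(abc)^{1+\ep}\]
for coprime non-zero integers with $a+b=c$. Writing $H(\Bx)=\max_i|x_i|$, we may state the first as follows.

\begin{conjecture}[Vojta's conjecture for projective space]\label{conj:P}
Let $F\in\bZ[X_0,\dots,X_N]$ be a form of degree $d$ whose divisor on $\bP^N$ has normal crossings, and let $\ep>0$. Then there is a proper closed subset $Z\subset\bP^N$ such that
\[|F(\Bx)|\gg_{F,\ep} H(\Bx)^{d-N-1-\ep}\]
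for all non-zero $\Bx\in\bZ^{N+1}$ which do not lie over $Z$.
\end{conjecture}

When $F$ splits into linear factors over $\ol\bQ$, this follows from Schmidt's Subspace Theorem. Corvaja and Zannier \cite{CZ} and Evertse and Ferretti \cite{EF} proved a weaker inequality, in which each geometric component is weighted by the reciprocal of its degree. The conjecture itself is open already for plane curves.

P.~Vojta placed Conjecture \ref{conj:P} in a much wider framework \cite[Conjecture 3.4.3]{V1}. It is the case $X=\bP^N$, $S=\{\infty\}$ of the following statement, in which $m_S$ denotes the proximity function.

\begin{conjecture}[Vojta's main conjecture over $\bQ$]\label{conj:X}
Let $X$ be a smooth projective variety over $\bQ$, let $D$ be a normal crossings divisor and $A$ an ample divisor on $X$, let $S$ be a finite set of places containing $\infty$, and let $\ep>0$. Then
\[m_S(D,P)+h_{K_X}(P)\leq \ep h_A(P)+O(1)\]
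for all $P\in X(\bQ)$ outside a proper closed subset.
\end{conjecture}

The known routes from Vojta's conjectures to the $abc$-conjecture pass through algebraic points or through specially constructed varieties. In \cite{V2} Vojta showed that his conjecture for algebraic points of bounded degree implies a version with the truncated counting function $N^{(1)}$, of which the $abc$-conjecture is the simplest instance. In \cite{V3} he derived the $abc$-conjecture from Conjecture \ref{conj:X}, applied to smooth models of the hypersurfaces
\[\prod_{i=1}^n x_i^i+\prod_{i=1}^n y_i^i+\prod_{i=1}^n z_i^i=0\]
in $(\bP^2)^n$. Silverman \cite{Sil} interpreted Conjecture \ref{conj:X} on blow-ups as a bound for greatest common divisors, and Yasufuku \cite{Yas} obtained a special case of the $abc$-conjecture from certain iterated blow-ups of the plane. In these works the divisibility conditions are built into the geometry of $X$, whereas Conjecture \ref{conj:P} mentions no prime at all. As far as we know, it has been open whether Conjecture \ref{conj:P} implies the $abc$-conjecture, let alone Conjecture \ref{conj:X}.

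Our main result is that it implies both.

\begin{theorem}\label{MT}
The following four statements are equivalent.
\begin{enumerate}
\item Conjecture \ref{conj:P} holds for all $N$.
\item For all $n\geq1$, all $P_1,\dots,P_n\in\bZ[X_1,\dots,X_n]$ and all $\ep>0$ we have
\[|P_1(\Bx)\cdots P_n(\Bx)|\gg \left|\det\left(\frac{\partial P_i}{\partial X_j}(\Bx)\right)\right| H(\Bx)^{-\ep}\]
for all $\Bx\in\bZ^n$ outside a proper closed subset of $\bA^n$.
\item Conjecture \ref{conj:X} holds.
\item For all $X,D,A,\ep$ as in Conjecture \ref{conj:X} we have
\[h_{K_X+D}(P)\leq N^{(1)}(D,P)+\ep h_A(P)+O(1)\]
for all $P\in X(\bQ)$ outside a proper closed subset.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Conjecture \ref{conj:P} implies the $abc$-conjecture. It also implies that $X(\bQ)$ is not Zariski dense in any variety $X/\bQ$ of general type and positive dimension.
\end{corollary}

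Statement (2) is a form of Vojta's conjecture with no geometric hypotheses. The pair $(F(x,y),y)$, with $F$ an irreducible binary form, gives Roth's theorem. The pair $(x^3-y^2,x)$ gives Hall's inequality $|x^3-y^2|\gg|x|^{1/2-\ep}$ outside a curve.

We do not prove any of the four statements, only their equivalence. The argument uses projective spaces of unbounded dimension, and the ground field is $\bQ$ throughout.

\section{The ideas in more detail}

Here we introduce the inequality through which all of our implications pass, and state the three theorems from which Theorem \ref{MT} is assembled.

\subsection{A volume inequality}
It is convenient to treat a sequence of counterexamples as a single point, in the manner of Robinson and Roquette \cite{RR}. Fix a non-principal ultrafilter on $\bN$ and real numbers $T_\nu>1$ tending to infinity. Limits in $\nu$, and the words ``almost all $\nu$'', refer to the ultrafilter.

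Let $\cZ$ be the ring of sequences of integers $(z_\nu)$ with $|z_\nu|\leq T_\nu^{O(1)}$, two sequences being identified when they agree for almost all $\nu$. Let $\cQ$ be its field of fractions, and let $\bL$ be the algebraic closure of $\cQ$ in the ultrapower of $\bC$. For $x\in\bL$ put
\[\|x\|=\lim_\nu |x_\nu|^{1/\log T_\nu}.\]
The usual bounds for the roots of a polynomial give $0<\|x\|<\infty$ when $x\neq0$. Thus $\|\cdot\|$ is a \emph{non-archimedean} absolute value on $\bL$. It is trivial on $\ol\bQ$ and invariant under complex conjugation. We write $\fo$ for its valuation ring.

We extend $\|\cdot\|$ to differential forms by means of Temkin's K\"ahler seminorm \cite{Tem}.

\begin{definition}
For $\alpha\in\bigwedge^n\Omega_{\bL/\bQ}$, let $\|\alpha\|$ be the infimum of $\max_i\|a_i\|$ over all finite expressions
\[\alpha=\sum_i a_i\dlog f_{i1}\wedge\dots\wedge\dlog f_{in},\qquad a_i\in\bL,\quad f_{ij}\in\bL^\times.\]
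We say that the \emph{volume inequality} holds if, for every choice of ultrafilter and of $(T_\nu)$, and for all algebraically independent $x_1,\dots,x_n\in\cZ$, we have
\begin{equation}\label{vol}
\|dx_1\wedge\dots\wedge dx_n\|\geq1.
\end{equation}
\end{definition}

The seminorm is ultrametric, and it satisfies
\[\|a\alpha\|=\|a\|\,\|\alpha\|,\qquad \|\alpha\wedge\beta\|\leq\|\alpha\|\,\|\beta\|,\qquad \|df\|\leq\|f\|.\]
Informally, (\ref{vol}) says that a generic integer point cannot lie in a box with algebraic sides whose volume is a negative power of $T_\nu$.

\subsection{From projective space to the volume inequality}

\begin{theorem}\label{thmA}
Conjecture \ref{conj:P} implies the volume inequality.
\end{theorem}

Conjecture \ref{conj:P} only sees boxes whose sides are smooth and transversal. A general box is singular at infinity, and the usual remedy of blowing up would take us out of projective space. We add variables instead. The ratios which a blow-up would adjoin are replaced by rational approximations with one large common denominator $q$. The rounding errors keep the new point generic, and Pell's equation removes the freedom in the choice of $q$, so that all powers of $q$ cancel in the end.

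\subsection{From the volume inequality to arbitrary varieties}
Call $z\in\cZ$ \emph{small} if $\|z\|=1$, and let $\cR$ be the ring obtained from $\cZ$ by inverting all small elements. A point of $Y(\bL)$, for a variety $Y/\bQ$, is \emph{generic} if it lies on no proper closed subset. It then embeds $\bQ(Y)$ in $\bL$, and we identify functions and forms on $Y$ with their images.

\begin{theorem}\label{thmB}
Assume the volume inequality. Let $Y$ be a smooth affine variety over $\bQ$ with stably trivial cotangent bundle, and let $\omega$ be a nowhere vanishing form of top degree on $Y$. Then $\|\omega\|\geq1$ at every generic point in $Y(\cR)$.
\end{theorem}

A point of $Y$ satisfies the equations of $Y$, so (\ref{vol}) cannot be applied to its coordinates. We apply it to the coefficients of $\dim Y$ hyperplanes through the point. These can be algebraically independent, and no volume is lost if the hyperplanes are transversal to $Y$ over $\cR$.

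\begin{theorem}\label{thmC}
The volume inequality implies statement (4) of Theorem \ref{MT}.
\end{theorem}

For this we replace $X$ by an affine variety of frames, in the spirit of Jouanolou's device \cite{Jou}, and lift rational points to it by reduction theory. Truncation comes from sorting primes by their exponents modulo a large integer, an idea we take from Vojta \cite[\S3]{V3}.

\subsection*{Notation}
Varieties are integral. Varieties, closed subsets and algebraic independence are over $\bQ$ unless we say otherwise. For $F\subset\bL$ we write $\ol F$ for the algebraic closure of $F$ in $\bL$, and $\dlog f=df/f$. An element of $\bL$ is real if it is fixed by complex conjugation. The symbol $|\cdot|$ always denotes an ordinary absolute value or Euclidean length. Heights and counting functions are as in \cite[\S1]{V2}. In particular $N^{(1)}(D,P)$ is, up to $O(1)$, the sum of $\log p$ over the primes $p$ modulo which $P$ meets $D$.

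\section{Generic points and the K\"ahler seminorm}

\subsection{Small elements and rounding}
Non-zero elements of $\cZ$, and hence of $\cR$, have absolute value at least $1$. So units of $\cR$ have absolute value $1$. The small elements generate a subfield of $\cR\cap\fo$ containing $\bQ$. The Euclidean algorithm, applied termwise, shows that finitely generated ideals of $\cZ$ are principal.

\begin{lemma}\label{lem:small}
Let $F\subset\bL$ be a countable field. There is a positive small element which is transcendental over $F$. Moreover, for each real $y\in\bL$ there is $z\in\cZ$, transcendental over $F$, with $\|y-z\|\leq1$.
\end{lemma}

\begin{proof}
The sequences $(\lceil t\log T_\nu\rceil)$ with $1\leq t\leq2$ give uncountably many distinct positive small elements, while $\ol F$ is countable. For the second claim, let $z_0=(\lfloor y_\nu\rfloor)$ and add to it a small element transcendental over $F(z_0)$.
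\end{proof}

We call such a $z$ a \emph{rounding} of $y$. Roundings are always chosen transcendental over the field generated by all elements introduced before them.

A variety has only countably many closed subsets. Hence a Zariski dense set of rational points contains a sequence which eventually avoids each proper closed subset. We call this a \emph{generic sequence}. In positive dimension its heights tend to infinity.

\subsection{Triangular bases}
The next two lemmas belong to the theory developed in \cite{Tem}. We give direct proofs of the forms we need.

\begin{lemma}\label{lem:alg}
Let $F\subset\bL$ be a finitely generated field and let $f\in\ol F^\times$. Then $\dlog f$ is an $\fo$-linear combination of forms $\dlog g$ with $g\in F^\times$.
\end{lemma}

\begin{proof}
By resolution of singularities there are a smooth projective model $V$ of $F$ and a simple normal crossings divisor $E\subset V$ with the following properties: the normalization $\pi\colon V'\to V$ of $V$ in $F(f)$ is \'etale over $V\setminus E$, and $f$ is a unit on $\pi^{-1}(V\setminus E)$.

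Regard $\dlog f$ as a rational section of the locally free sheaf $\pi^*\Omega^1_V(\log E)$. It is regular over $V\setminus E$. It is also regular at the generic point of each component $E'$ of $\pi^{-1}(E)$, because in characteristic zero the map $\pi^*\Omega^1_V(\log E)\to\Omega^1_{V'}(\log E')$ is an isomorphism there. Since $V'$ is normal, it is regular everywhere.

As $V'$ is proper, $\fo$ contains the local ring of some point $c\in V'$. The stalk of $\Omega_V^1(\log E)$ at $\pi(c)$ is generated by logarithmic differentials of units and of local equations of components of $E$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:tri}
Let $x_1,\dots,x_r\in\bL$ be algebraically independent, put $F_j=\bQ(x_1,\dots,x_j)$, and let $\Sigma\subset\ol{F_r}^{\,\times}$ be finite. Then there are $\theta_j\in\ol{F_{j-1}}$ such that $\dlog f$ lies in the $\fo$-span of $\dlog(x_1-\theta_1),\dots,\dlog(x_r-\theta_r)$ for all $f\in\Sigma$.
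\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. By Lemma \ref{lem:alg} we may assume that $\Sigma\subset F_r^\times$. After factoring, we may assume that each element of $\Sigma$ either lies in $\ol{F_{r-1}}$ or equals $x_r-\theta$ with $\theta\in\ol{F_{r-1}}$. Among these $\theta$ choose $\theta_r$ with $\|x_r-\theta_r\|$ minimal, and put $\theta_r=0$ if there are none. For any other $\theta$ we have
\[\dlog(x_r-\theta)=\frac{x_r-\theta_r}{x_r-\theta}\dlog(x_r-\theta_r)+\frac{\theta_r-\theta}{x_r-\theta}\dlog(\theta_r-\theta),\]
and both coefficients lie in $\fo$. Now apply the inductive hypothesis to the elements $\theta_r-\theta$ together with $\Sigma\cap\ol{F_{r-1}}$.
\end{proof}

\begin{corollary}\label{cor:tri}
If $x_1,\dots,x_n\in\bL$ are algebraically independent and $\|dx_1\wedge\dots\wedge dx_n\|<1$, then there are $\theta_j\in\ol{\bQ(x_1,\dots,x_{j-1})}$ with $\prod_{j=1}^n\|x_j-\theta_j\|<1$.
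\end{corollary}

\begin{proof}
Write $dx_1\wedge\dots\wedge dx_n=\sum_i a_i\bigwedge_j\dlog f_{ij}$ with all $\|a_i\|<1$. Extend $x_1,\dots,x_n$ to an algebraically independent list $x_1,\dots,x_r$ over which every $f_{ij}$ is algebraic, and apply Lemma \ref{lem:tri}. The forms $e_j=\dlog(x_j-\theta_j)$ are triangular with respect to the $dx_j$. Hence they are linearly independent over $\bL$, and
\begin{equation}\label{eq:tri}
dx_1\wedge\dots\wedge dx_n=\prod_{j=1}^n(x_j-\theta_j)\cdot e_1\wedge\dots\wedge e_n.
\end{equation}
When we expand our first expression in the $e_j$, every coefficient has absolute value less than $1$. Comparison with (\ref{eq:tri}) gives the claim.
\end{proof}

\subsection{The Jacobian inequality}

\begin{proposition}\label{prop:jac}
The volume inequality is equivalent to statement (2) of Theorem \ref{MT}.
\end{proposition}

\begin{proof}
Let $J$ be the Jacobian determinant of non-zero polynomials $P_1,\dots,P_n$. At a generic point $x\in\cZ^n$ we have
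\begin{equation}\label{eq:jac}
\bigwedge_{i}\dlog P_i(x)=\frac{J(x)}{P_1(x)\cdots P_n(x)}\,dx_1\wedge\dots\wedge dx_n.
\end{equation}
If (2) fails then $J\neq0$, and there is a generic sequence $\Bx_\nu$ on which $|P_1\cdots P_n|<|J|H^{-\ep}$. Take $T_\nu=H(\Bx_\nu)$. The fraction in (\ref{eq:jac}) then has absolute value greater than $1$, while the left side has seminorm at most $1$. So (\ref{vol}) fails.

Conversely, suppose that (\ref{vol}) fails at $x$. By Corollary \ref{cor:tri} and (\ref{eq:tri}) we have $e_1\wedge\dots\wedge e_n=c\,dx_1\wedge\dots\wedge dx_n$ with $\|c\|>1$. By Lemma \ref{lem:alg}, each $e_j$ is an $\fo$-linear combination of forms $\dlog P(x)$ with $P$ an integer polynomial. On expanding, we find $P_1,\dots,P_n$ for which the fraction in (\ref{eq:jac}) has absolute value greater than $1$. But (2) would bound it by $\max_i\|x_i\|^\ep$ for every $\ep>0$.
\end{proof}

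\section{On the volume inequality for affine space}

In this section we prove Theorem \ref{thmA}, so we assume Conjecture \ref{conj:P} throughout.

\subsection{Boxes at a point}

\begin{lemma}\label{lem:box}
Let $z_1,\dots,z_N\in\bQ[Y_1,\dots,Y_N]$ have a common zero $y^0\in\ol\bQ^N$ at which their differentials are linearly independent. Let $q\in\cZ\setminus\{0\}$, and let $y\in q^{-1}\cZ^N$ be a generic point of $\bA^N$ with $\|y_i-y_i^0\|<1$ for all $i$. Then
\[\prod_{i=1}^N\|z_i(y)\|\geq\|q\|^{-N-1}.\]
\end{lemma}

\begin{proof}
Let $P_0\in\bA^N\subset\bP^N$ be the closed point defined by $y^0$, with maximal ideal $\fm\subset\bQ[Y_1,\dots,Y_N]$ and ideal sheaf $\cI$ on $\bP^N$. Put $\rho=\max_i\|y_i-y_i^0\|<1$. Every $g\in\fm^L$ satisfies $\|g(y)\|\leq\rho^L$. As $y$ is generic we have $z_i(y)\neq0$, so we may fix $L\geq2$ with $\rho^L<\min_i\|z_i(y)\|$.

Choose $d\geq\max_i\deg z_i$ such that $\cI^L(d)$ is globally generated. The linear system spanned by $H^0(\bP^N,\cI^L(d))$ and the degree $d$ homogenization of $z_i$ has no base point other than $P_0$. Apply Bertini's theorem for $i=1,\dots,N$ in turn, each time to $\bP^N$ and to all intersections of the hypersurfaces already chosen. We obtain forms $F_1,\dots,F_N$ of degree $d$ over $\bQ$ with
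\[F_i(1,Y)\equiv z_i\pmod{\fm^L},\]
whose zero loci are smooth and transversal away from $P_0$. They are also smooth and transversal at $P_0$, since $L\geq2$. Hence Conjecture \ref{conj:P} applies to an integer multiple of $F=F_1\cdots F_N$.

The vector $(q,qy)\in\cZ^{N+1}$ avoids the exceptional set for almost all $\nu$, and the largest absolute value of its coordinates is $\|q\|$. Our choice of $L$ gives $\|F_i(1,y)\|=\|z_i(y)\|$. Therefore
\[\|q\|^{Nd}\prod_i\|z_i(y)\|=\|F(q,qy)\|\geq\|q\|^{Nd-N-1-\ep}\]
for every $\ep>0$.
\end{proof}

\subsection{Triangular systems of polynomials}
The following proposition is the main step.

\begin{proposition}\label{prop:main}
Let $B,x_1,\dots,x_n\in\cZ$ be algebraically independent, with $n\geq 1$ and $\|B\|>1$. Let $\Psi_j\in\bQ[B^{\pm1},x_1,\dots,x_{j-1}]$ for $1\leq j\leq n$. Then
\[\|B\|\prod_{j=1}^n\|x_j-\Psi_j\|\geq1.\]
\end{proposition}

\begin{proof}
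Put $\delta_j=\|x_j-\Psi_j\|>0$. Choose positive integers $m_1,\dots,m_n$ in turn, so large that $\|x_j\|<\|B\|^{m_j}$ and
\[B^{-m_j}\Psi_j=\Phi_j(B^{-1},x_1B^{-m_1},\dots,x_{j-1}B^{-m_{j-1}})\]
for a polynomial $\Phi_j$ over $\bQ$ divisible by its first variable. Then choose $m>\max_j m_j$ with
\begin{equation}\label{eq:m}
\|B\|^{-m}\leq\|B\|^{-m_j}\delta_j\qquad(1\leq j\leq n).
\end{equation}
Let $u$ be a rounding of $B^m$.

We next construct the common denominator. Let $\lambda\in\bL$ be the sequence $(1+\sqrt2)^{\lceil C\log T_\nu\rceil}$, with $C$ so large that $\|\lambda\|\geq\|B\|^{m+1}$. Take positive small elements $\alpha,\beta$ algebraically independent over $\bQ(B,x_1,\dots,x_n,u,\lambda)$, and define $p,q\in\cZ$ by
\[p+q\sqrt2=(\alpha+\beta\sqrt2)\lambda.\]
Then $p-q\sqrt2=\pm(\alpha-\beta\sqrt2)/\lambda$. It follows that $p,q$ are algebraically independent over $\bQ(B,x_1,\dots,x_n,u)$, and that
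\[\|q\|=\|\lambda\|\geq\|B\|^{m+1},\qquad \|p^2-2q^2\|\leq1,\qquad \|p/q-\sqrt2\|<1.\]

Let $t$ be a rounding of $q/B$, and put $\kappa=t/q$. For $1\leq j\leq n$ let $v_j$ be a rounding of $qx_j/(\kappa^{m-m_j}u)$. With $N=2n+5$, consider the point
\[y=\big(\pi,\kappa,\mu,\zeta,\eta,(\xi_j)_j,(\sigma_j)_j\big)=\frac1q\big(p,t,u,1,B,(x_j)_j,(v_j)_j\big)\]
of $\bA^N$. Its coordinates generate the same field as the $N$ algebraically independent elements $B,x_j,u,p,q,t,v_j$. So $y$ is generic.

We have $\|\kappa B-1\|\leq\|B\|/\|q\|\leq\|B\|^{-m}$ and $\|uB^{-m}-1\|\leq\|B\|^{-m}$. Hence
\begin{equation}\label{eq:approx1}
\|\kappa^{m-l}uB^{-l}-1\|\leq\|B\|^{-m}\qquad(0\leq l\leq m),
\end{equation}
and consequently
\begin{equation}\label{eq:approx2}
\|\kappa-B^{-1}\|\leq\|B\|^{-m},\qquad\|\sigma_j-x_jB^{-m_j}\|\leq\|B\|^{-m}.
\end{equation}
In particular $y$ is at distance less than $1$ from $y^0=(\sqrt2,0,\dots,0)$.

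The table lists $N$ polynomials in the coordinates of $\bA^N$, with upper bounds for their absolute values at $y$.
\[\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l}
\text{polynomial}&\text{bound at }y\\ \hline
\pi^2-2&\|q\|^{-2}\\
\kappa&\|B\|^{-1}\\
\mu&\|B\|^{m}\|q\|^{-1}\\
\zeta-\kappa\eta&\|B\|\,\|q\|^{-2}\\
\eta-\kappa^{m-1}\mu&\|B\|^{1-m}\|q\|^{-1}\\
\xi_j-\sigma_j\kappa^{m-m_j}\mu\quad(1\leq j\leq n)&\|B\|^{m_j}\|q\|^{-2}\\
\sigma_j-\Phi_j(\kappa,\sigma_1,\dots,\sigma_{j-1})\quad(1\leq j\leq n)&\|B\|^{-m_j}\delta_j
\end{array}\]
The first three bounds are immediate. The fourth value is $(1-\kappa B)/q$. The fifth is $(B-\kappa^{m-1}u)/q$, and we use (\ref{eq:approx1}) with $l=1$. The sixth is
\[\frac{\kappa^{m-m_j}u}{q^2}\left(\frac{qx_j}{\kappa^{m-m_j}u}-v_j\right),\]
and we use (\ref{eq:approx1}) with $l=m_j$. For the last, the coefficients and arguments of $\Phi_j$ lie in $\fo$. So by (\ref{eq:approx2}) the value is within $\|B\|^{-m}$ of $B^{-m_j}(x_j-\Psi_j)$, and (\ref{eq:m}) applies.

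All of these polynomials vanish at $y^0$. Their differentials there are
\[2\sqrt2\,d\pi,\quad d\kappa,\quad d\mu,\quad d\zeta,\quad d\eta,\quad d\xi_j,\quad d\sigma_j-c_j\,d\kappa\]
for some $c_j\in\bQ$, and these are linearly independent. The product of the bounds in the table is
\[\|q\|^{-2n-6}\|B\|\prod_j\delta_j.\]
Since $2n+6=N+1$, Lemma \ref{lem:box} completes the proof.
\end{proof}

\subsection{Approximating algebraic functions}
It remains to replace the algebraic elements $\theta_j$ of Corollary \ref{cor:tri} by polynomials. This requires some extra variables. What matters is that their number is bounded independently of $B$.

\begin{lemma}\label{lem:newton}
Let $x_1,\dots,x_j,B\in\cZ$ with $\|B\|>1$, and let $\theta\neq x_j$ be algebraic of degree $k$ over $\bQ(x_1,\dots,x_{j-1})$. Then there are a set $\cC\subset\cZ$ and an element $\Psi\in\bQ[B^{\pm1},\cC,x_1,\dots,x_{j-1}]$ such that
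\[\#\cC<2k,\qquad \|c\|\leq\|B\|\quad(c\in\cC),\qquad \|x_j-\Psi\|\leq\|x_j-\theta\|.\]
The set $\cC$ may be taken algebraically independent over any given countable subfield of $\bL$.
\end{lemma}

\begin{proof}
We use three facts.

(a) Given $y\in\bL^\times$, choose $e\in\bZ$ with $1<\|yB^{-e}\|\leq\|B\|$, and let $c,c'$ be roundings of the real and imaginary parts of $yB^{-e}$. Then $\|c\|,\|c'\|\leq\|B\|$ and
\[\|y-(c+c'\sqrt{-1})B^e\|<\|y\|.\]
If $y$ is real we may omit $c'$.

(b) If a polynomial has exactly $l\geq1$ roots, counted with multiplicity, in an open or closed disc of $\bL$, then its derivative has exactly $l-1$ roots there. This follows from the Newton polygon, since non-zero rational integers have absolute value $1$.

(c) If a polynomial $Q$ has exactly one root $z$ in an open disc of radius $R$, then Newton's iteration converges to $z$ from any point $b$ of the disc. Indeed, for $b\neq z$ we have $\|Q'(b)/Q(b)-1/(b-z)\|\leq1/R$, so the next iterate $b'$ satisfies $\|b'-z\|\leq\|b-z\|^2/R$.

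Let $P$ be the minimal polynomial of $\theta$. We build $\cC$ in stages, starting from the empty set. At each stage let $E$ be the topological closure in $\bL$ of the field $\bQ(\sqrt{-1},B,\cC,x_1,\dots,x_{j-1})$. Suppose that $\Delta$ is an open disc about $\theta$ which meets $E$ and contains exactly $l$ roots of $P$. At the start, any large disc will do, with $l=k$.

By (b), the derivative $P^{(l-1)}$ has exactly one root $z$ in $\Delta$, and by (c) we have $z\in E$. If $z=\theta$, which is always the case when $l=1$, we stop. Otherwise let $\rho>0$ be the largest distance from $\theta$ to a root of $P$ in $\Delta$. Applying (b) to the closed disc of radius $\rho$ about $\theta$ shows that $\|\theta-z\|\leq\rho$. Apply (a) to $\theta-z$ and adjoin $c,c'$ to $\cC$. The enlarged field $E$ meets the open disc of radius $\rho$ about $\theta$, which contains fewer than $l$ roots of $P$, and we continue with that disc. Thus we reach $\theta\in E$ with $\#\cC\leq2k-2$.

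Put $\delta=\|x_j-\theta\|>0$. Approximate $\theta$ to within $\delta$ by an element of $\bQ(\sqrt{-1},B,\cC,x_1,\dots,x_{j-1})$, and take its real part. As $x_j$ is real, this gives $G_1,G_2\in\bQ[B,\cC,x_1,\dots,x_{j-1}]$ with $\|x_j-G_1/G_2\|\leq\delta$. Applying (a) to $1/G_2$ gives one more element $c$, which we adjoin to $\cC$, with $\|1-cB^eG_2\|<1$. For $L$ large we may then take
\[\Psi=cB^eG_1\sum_{i=0}^{L}(1-cB^eG_2)^i.\]
The last assertion of the lemma holds because all elements of $\cC$ are roundings.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Suppose that (\ref{vol}) fails for algebraically independent $x_1,\dots,x_n\in\cZ$. Corollary \ref{cor:tri} gives elements $\theta_j$ with $\delta=\prod_j\|x_j-\theta_j\|<1$. Let $k$ be the sum of the degrees of the $\theta_j$ over the respective fields $\bQ(x_1,\dots,x_{j-1})$. Let $B$ be a rounding of $(\lceil T_\nu^\gamma\rceil)$, where $\gamma>0$ is so small that
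\[\|B\|^{2k+1}\delta<1.\]
Apply Lemma \ref{lem:newton} to each $\theta_j$. We obtain elements $\Psi_j$ and, in total, elements $c_1,\dots,c_l$ with $l\leq2k$, such that $B,c_1,\dots,c_l,x_1,\dots,x_n$ are algebraically independent. Now apply Proposition \ref{prop:main} to the list $c_1,\dots,c_l,x_1,\dots,x_n$, attaching the zero polynomial to each $c_i$. It gives
\[1\leq\|B\|\prod_i\|c_i\|\prod_j\|x_j-\Psi_j\|\leq\|B\|^{2k+1}\delta,\]
a contradiction. \qed

\section{Affine varieties with stably trivial cotangent bundle}

In this section we prove Theorem \ref{thmB}, so we assume the volume inequality.

We first note that (\ref{vol}) extends to algebraically independent $x_1,\dots,x_n\in\cR$. Take a small common denominator and multiply it by a suitable small element. This gives a small $w$, transcendental over $\bQ(x_1,\dots,x_n)$, with all $wx_i\in\cZ$. Then
\[1\leq\|dw\wedge d(wx_1)\wedge\dots\wedge d(wx_n)\|=\|w^n\,dw\wedge dx_1\wedge\dots\wedge dx_n\|\leq\|dx_1\wedge\dots\wedge dx_n\|.\]

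\begin{proof}[Proof of Theorem \ref{thmB}]
We may replace $Y$ by $Y\times\bA^l$, taking the new coordinates to be small and algebraically independent over $\bQ(Y)$. Wedging $\omega$ with their differentials does not increase $\|\omega\|$. So, writing $A=\bQ[Y]\subset\cR$, we may assume that $\Omega_{A/\bQ}$ is free, with a basis $\omega_1,\dots,\omega_n$ whose exterior product is $\omega$.

Let $z=(z_1,\dots,z_r)^T$ be a list of generators of the $\bQ$-algebra $A$. The surjection $A^r\to\Omega_{A/\bQ}$ defined by the $dz_i$ splits, so its kernel $I$ satisfies $I\oplus A^n\cong A^r$. Appending $n$ zeros to the list replaces $I$ by $I\oplus A^n$, so we may assume that the kernel is free. There is then a matrix $\Gamma\in\GL_r(A)$ with
\[\Gamma\,dz=(\omega_1,\dots,\omega_n,0,\dots,0)^T.\]
Let $M$ be an $n\times r$ matrix of small elements which are algebraically independent over $\bQ(Y)$, and let $M_1$ consist of its first $n$ columns. Put
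\[C=M\Gamma,\qquad c=Cz.\]
The entries of $C$ and $c$ lie in $\cR$. They are the coefficients of $n$ affine hyperplanes through $z$.

Modulo the $dC_{ij}$ we have $dc\equiv C\,dz=M_1(\omega_1,\dots,\omega_n)^T$. Modulo the $\omega_i$ we have $dC\equiv(dM)\Gamma$. Therefore
\[\bigwedge_{i,j}dC_{ij}\wedge\bigwedge_i dc_i=\det M_1\cdot\bigwedge_{i,j}dC_{ij}\wedge\omega=\pm\det M_1\,(\det\Gamma)^n\bigwedge_{i,j}dM_{ij}\wedge\omega.\]
The right side is non-zero, so the $C_{ij}$ and $c_i$ are algebraically independent. Hence the left side has seminorm at least $1$. On the other hand $\det M_1$ and the $M_{ij}$ are small, and $\det\Gamma$ is a unit of $\cR$. So the right side has seminorm at most $\|\omega\|$.
\end{proof}

\section{Truncated counting functions and the $abc$-conjecture}

We now prove Theorem \ref{thmC}, and then Theorem \ref{MT}.

Let $X$ and $D$ be given, with $n=\dim X\geq1$. We may assume that $D=D_1+\dots+D_r$ has smooth components. Indeed, take a log resolution $\pi\colon X'\to X$ and put $D'=(\pi^*D)_{\mathrm{red}}$. Then $K_{X'}+D'-\pi^*(K_X+D)$ is effective, $N^{(1)}$ changes by $O(1)$, and $\pi^*A$ is big. So (4) for $(X',D')$ implies (4) for $(X,D)$; see \cite[Lemma 3.2]{V2} and the paragraph after it. We may also assume that $X\subset\bP^m$ and that $h_A=h$ is the usual logarithmic height.

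Choose integer forms $a_{ij}$ generating the homogeneous ideal of $D_i$ in $\bP^m_\bQ$. For $P\in X(\bQ)\setminus D$ with primitive integer coordinates $\Bx$, put $S_i(P)=\gcd_j a_{ij}(\Bx)$. Then $\log S_i$ is a counting function for $D_i$, and for some constant $C_0$ we have
\begin{equation}\label{eq:count}
N^{(1)}(D,P)=\log\rad(S_1\cdots S_r)+O(1),\qquad \sum_i\log S_i\leq C_0h(P)+O(1).
\end{equation}

\subsection{A variety of frames}
For $P\in X$ let $\widehat T_P$ be the $(n+1)$-dimensional vector space lying over the embedded tangent space at $P$. Let $Y\subset\GL_{m+1}$ consist of the matrices $g$, with columns $g_0,\dots,g_m$, such that $P=[g_0]$ lies on $X$ and $g_0,\dots,g_n$ span $\widehat T_P$.

Let $G\subset\GL_{m+1}$ be the group of block upper triangular matrices with diagonal blocks of sizes $1,n,m-n$. For $b\in G$ we write $b_0$ and $b_1$ for the first two of these blocks. The variety $Y$ is the inverse image of a closed copy of $X$ in the flag variety $\GL_{m+1}/G$. So $Y$ is smooth and affine, and $Y\to X$ is a principal $G$-bundle which is locally trivial in the Zariski topology.

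By a \emph{chart} we mean an affine open set $U\subset X$ with the following data:
\begin{itemize}
\item a section $\gamma\colon U\to Y$;
\item regular functions $t_1,\dots,t_n$ whose differentials form a basis of $\Omega_U$;
\item an equation $f_i$ for each $D_i\cap U$, which is either $1$ or one of the $t_j$, with no $t_j$ used twice.
\end{itemize}
Charts cover $X$. Over a chart we write $g=\gamma(P)b$ with $b\in G$.

Since $T_PX=\operatorname{Hom}(\langle g_0\rangle,\widehat T_P/\langle g_0\rangle)$, the maps $g_0\mapsto g_j$ for $1\leq j\leq n$ trivialize the pull-back of $T_X$ to $Y$. The bundle $\Omega_{Y/X}$ is trivialized by the entries of $b^{-1}db$ in the positions allowed by $G$; modulo $\Omega_X$ these do not depend on the chart. Let $\mu(b)$ be their exterior product. As $Y$ is affine, $\Omega_Y$ is trivial. The two trivializations give a nowhere vanishing top form, which over a chart is
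\begin{equation}\label{eq:omegaY}
\omega_Y=\phi\,\frac{b_0^n}{\det b_1}\,dt_1\wedge\dots\wedge dt_n\wedge\mu(b),
\end{equation}
with $\phi$ a unit on $U$.

Next we bring in $D$. Let $I_i\subset\bQ[Y]$ be the invertible ideal of the inverse image of $D_i$; it is generated by the $a_{ij}(g_0)$. With indeterminates $s_1,\dots,s_r$, let $Y'$ be the spectrum of the $\bQ[Y]$-algebra generated by all $s_i^{-1}I_i$ and $s_iI_i^{-1}$. Over a chart, $Y'$ is the product of $Y$ with $\bG_m^r$, the new coordinates being $\tau_i=s_i/f_i$.

Fix an integer $e\geq1$, put $\cV=\{0,\dots,e\}^r\setminus\{0\}$, and define $W\subset Y'\times\bA^{\cV}$ by the equations
\[s_i=\prod_{v\in\cV}w_v^{v_i}\qquad(1\leq i\leq r).\]
When $D=0$ we simply have $W=Y$.

\begin{lemma}\label{lem:W}
The scheme $W$ is a smooth affine variety with stably trivial cotangent bundle and function field $\bQ(Y)(w_v:v\in\cV)$. The form
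\[\omega_W=\frac{1}{s_1\cdots s_r}\,\omega_Y\wedge\bigwedge_{v\in\cV}dw_v\]
is regular and nowhere vanishing on $W$. A generic point $(g,w)$ of $W$ lies in $W(\cR)$ if $g\in Y(\cR)$, all $w_v\in\cR$, and $I_i\cR=s_i\cR$ for all $i$.
\end{lemma}

\begin{proof}
The bundle $\Omega_{Y'/Y}$ has basis $\dlog\tau_1,\dots,\dlog\tau_r$. So $\Omega_{Y'}$ is trivial, and
\[\omega_Y\wedge\bigwedge_i\dlog\tau_i=\frac{\omega_Y}{s_1\cdots s_r}\wedge ds_1\wedge\dots\wedge ds_r\]
is regular and nowhere vanishing on $Y'$. The forms $ds_i=\tau_i\,df_i+f_i\,d\tau_i$ are linearly independent at every point, because $D$ has simple normal crossings. Hence $s\colon Y'\to\bA^r$ is smooth, $\Omega_{Y'/\bA^r}$ is stably trivial, and its determinant is generated by $\omega_Y/(s_1\cdots s_r)$.

The projection $W\to\bA^\cV$ is a base change of $s$. This gives the assertions on smoothness, on the cotangent bundle and on $\omega_W$. The projection is open, so the locus $\prod_v w_v\neq0$ is dense in $W$. That locus is an open subset of $Y\times\bG_m^\cV$, so $W$ is integral with the stated function field.

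Finally, if $I_i\cR=s_i\cR$, then $s_i^{-1}I_i\subset\cR$ and $s_iI_i^{-1}\subset I_iI_i^{-1}\cR=\cR$.
\end{proof}

\subsection{Reduced frames}

\begin{lemma}\label{lem:red}
Every coset in $G(\cQ)/G(\cZ)$ contains a matrix $b$ such that all entries of $b^{-1}db$ have seminorm at most $1$.
\end{lemma}

\begin{proof}
By Hermite's theorem, every lattice in $\bR^l$ has a basis whose product of lengths is at most a constant, depending only on $l$, times the covolume. Apply this termwise to the lattice spanned by the columns of each diagonal block of a representative, and order each basis by increasing length. The non-zero vectors of these lattices have length at least $T_\nu^{-O(1)}$. So the new bases, and with them the change of basis matrices, have size $T_\nu^{O(1)}$.

We may therefore assume that each diagonal block has the form $ka'$, where $k\in\GL_l(\fo\cap\cQ)$ and $a'$ is diagonal with entries of non-decreasing absolute value. Gaussian elimination with row pivoting writes $k$ as a product of a permutation matrix, a lower unipotent matrix and an upper triangular matrix, all in $\GL_l(\fo\cap\cQ)$. Assembling the blocks, we obtain
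\[b=\varpi\,\ell\,a\,u.\]
Here $\varpi$ is a permutation matrix, $\ell$ is block diagonal and lower unipotent with entries in $\fo$, and $u$ is upper unipotent. The matrix $a$ is diagonal, with $\|a_j\|\leq\|a_i\|$ whenever $j<i$ lie in the same block. After multiplying on the right by an upper unipotent matrix over $\cZ$, we may assume that $u$ also has entries in $\fo$. Now
\[b^{-1}db=u^{-1}\left(a^{-1}(\ell^{-1}d\ell)a+a^{-1}da\right)u+u^{-1}du.\]
The entries of $\ell^{-1}d\ell$, $a^{-1}da$ and $u^{-1}du$ have seminorm at most $1$. The $(i,j)$ entry of $\ell^{-1}d\ell$ vanishes unless $j<i$ lie in the same block, and conjugation by $a$ then multiplies it by $a_j/a_i\in\fo$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Suppose that (4) fails for some $\ep>0$. Then there is a generic sequence $P_\nu\in X(\bQ)\setminus D$ with
\begin{equation}\label{eq:bad}
h_{K_X+D}(P_\nu)>N^{(1)}(D,P_\nu)+\ep h(P_\nu).
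\end{equation}
Put $T_\nu=\exp h(P_\nu)$, so that the sequence defines a generic point $P\in X(\cQ)$. We use the variety $W$ attached to an integer $e>C_0/\ep$.

The compact space $X(\bR)$ is a finite union of compact sets, each contained in a chart. So almost all $P_\nu$ lie in a fixed compact subset of one chart $U$. Regular functions on $U$ are bounded on this set, and hence their values at $P$ lie in $\fo$.

\emph{Lifting to $Y$.} Since finitely generated ideals of $\cZ$ are principal, row reduction writes $\gamma(P)$ as the product of a matrix $g\in\GL_{m+1}(\cZ)$ and an upper triangular matrix. Thus $g=\gamma(P)b$ with $b\in G(\cQ)$. Multiplying $g$ on the right by an element of $G(\cZ)$, we may assume that $b$ is as in Lemma \ref{lem:red}.

For almost all $\nu$ the integer vectors $g_0$ and $g_0\wedge\dots\wedge g_n$ are primitive. Since $K_X\cong\cO_X(-n-1)\otimes(\det\widehat T)^{-1}$, and $\gamma^{\pm1}$ is bounded, we have termwise
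\begin{equation}\label{eq:hK}
h_{K_X}(P)=\log\frac{|g_0\wedge\dots\wedge g_n|}{|g_0|^{n+1}}+O(1)=\log\left|\frac{\det b_1}{b_0^n}\right|+O(1).
\end{equation}
Splitting $h_{D_i}$ into its counting and proximity functions gives
\begin{equation}\label{eq:hD}
h_{D_i}(P)=\log\left|\frac{S_i(P)}{f_i(P)}\right|+O(1).
\end{equation}

\emph{Lifting to $W$.} For each $\nu$ we define positive integers $w_v$ prime by prime. Given a prime $p$, write $\operatorname{ord}_pS_i=ek_i+v_i$ with $0\leq v_i<e$. If $v=(v_1,\dots,v_r)\neq0$, put one factor $p$ into $w_v$. For each $i$, put $p^{k_i}$ into the variable indexed by $e$ times the $i$-th unit vector. Then $S_i=\prod_vw_v^{v_i}$, and (\ref{eq:count}) gives
\begin{equation}\label{eq:w}
\sum_v\log w_v\leq N^{(1)}(D,P)+\frac{C_0}{e}h(P)+O(1).
\end{equation}
In particular these integers define elements $w_v\in\cZ$.

The point $(g,w)$ need not be generic, so we perturb it. Choose a matrix $M\in G(\cR)$ whose entries in the positions allowed by $G$ are small, and small elements $\lambda_v$, all of them together algebraically independent over $\bQ(g,w)$. Put
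\[g'=gM,\qquad b'=bM,\qquad w_v'=\lambda_vw_v.\]
The point $P$ is generic in $X$, and $(b',w')$ is generic in $G\times\bA^\cV$ over $\bQ(P)$. So $(g',w')$ is a generic point of $W$. Both $M$ and $M^{-1}$ have entries in $\cR\cap\fo$. The first column of $g'$ is a small multiple of $g_0$, and the value of $s_i$ is a small multiple of $S_i$. Hence $I_i\cR=S_i\cR=s_i\cR$, and Lemma \ref{lem:W} shows that $(g',w')\in W(\cR)$. By Theorem \ref{thmB},
\[\|\omega_W\|\geq1\]
at this point.

\emph{The upper bound.} We have
\[b'^{-1}db'=M^{-1}(b^{-1}db)M+M^{-1}dM,\]
so $\|\mu(b')\|\leq1$. By the definition of a chart we also have
\[\left\|\frac{dt_1\wedge\dots\wedge dt_n}{f_1\cdots f_r}\right\|\leq1.\]
The perturbation does not change the absolute values of $b_0$, $\det b_1$, $s_i$ or $w_v$. Hence (\ref{eq:omegaY}) and Lemma \ref{lem:W} give
\[\|\omega_W\|\leq\left\|\frac{b_0^n}{\det b_1}\right\|\,\prod_{i}\left\|\frac{f_i(P)}{S_i}\right\|\,\prod_v\|w_v\|.\]
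Taking logarithms and using (\ref{eq:hK}), (\ref{eq:hD}), (\ref{eq:w}) and (\ref{eq:bad}), we obtain
\[\log\|\omega_W\|\leq\lim_\nu\frac{N^{(1)}(D,P_\nu)-h_{K_X+D}(P_\nu)}{h(P_\nu)}+\frac{C_0}{e}\leq-\ep+\frac{C_0}{e}<0.\]
This contradiction proves the theorem. \qed

\subsection{Proof of Theorem \ref{MT} and Corollary \ref{cor}}
By Proposition \ref{prop:jac}, statement (2) is equivalent to the volume inequality. So Theorem \ref{thmA} gives (1)$\Rightarrow$(2), and Theorem \ref{thmC} gives (2)$\Rightarrow$(4). If $N_S$ denotes the counting function outside $S$, then
\[N^{(1)}(D,P)\leq N_S(D,P)+O(1)=h_D(P)-m_S(D,P)+O(1),\]
which gives (4)$\Rightarrow$(3). Taking $X=\bP^N$ and $S=\{\infty\}$ in (3) gives Conjecture \ref{conj:P} for primitive vectors, and the general case follows by homogeneity. This proves Theorem \ref{MT}.

For Corollary \ref{cor}, apply (4) with $X=\bP^1$, $D=[0]+[1]+[\infty]$ and $P=a/c$ to obtain the $abc$-conjecture. If $X$ is of general type, pass to a smooth projective model. There $K_X$ is big, so $h_{K_X}\geq\delta h_A-O(1)$ outside a proper closed subset, for some $\delta>0$. Statement (3) with $D=0$ and $\ep<\delta$ then bounds $h_A$ outside a proper closed subset, and Northcott's theorem finishes the proof. \qed

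\medskip
The only divisors to which we applied Conjecture \ref{conj:P} are the unions of $N$ smooth transversal hypersurfaces of equal degree constructed in Lemma \ref{lem:box}. We do not know whether one hypersurface is enough.

\begin{question}
Does Conjecture \ref{conj:P}, restricted to non-singular forms $F$, imply the $abc$-conjecture?
\end{question}

\end{document}
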